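\documentclass[12pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\md}{\mathrm{d}}
\newcommand{\vd}{\,\mathrm{d}}
\newcommand{\me}{\mathrm{e}}
\newcommand{\mi}{\mathrm{i}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\Dom}{\mathcal{O}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
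\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Lp}{L^p_\omega}
\newcommand{\av}[1]{[\![#1]\!]}

\title[Partial regularity for stochastic systems]{Partial regularity for nonlinear stochastic parabolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that weak solutions of nonlinear parabolic systems with nonlinear gradient noise are regular outside a closed random set, whose dimension obeys the bounds known for deterministic systems. For smooth coefficients the usual stochastic parabolicity suffices. For H\"older coefficients we find the exact threshold at which the result holds.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the interior regularity of solutions to nonlinear systems of stochastic partial differential equations (SPDEs)
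\begin{equation}\label{main}
\md u=[\dv A(x,t,u,Du)+b(x,t,u,Du)]\vd t+H^k(x,t,u,Du)\vd w^k_t
\end{equation}
in $\Q=\Dom\times(0,T)$. Here $\Dom\subset\R^n$ is open, $u$ takes values in $\R^N$, and $w^1,w^2,\dots$ are independent Wiener processes for a filtration $(\mathcal F_t)$ satisfying the usual conditions. The coefficients may be random and are only measurable in time. Randomly forced gradient flows of uniformly convex functionals have this form, as do strongly coupled diffusion systems with transport or conservative noise.

Let $z\in\R^{N\times n}$ be the gradient variable, and put $a=D_zA$ and $\sigma=(\sigma^k)=D_zH$. We always assume stochastic parabolicity: for some $\lambda>0$ and all values of the arguments of $a$ and $\sigma$,
\begin{equation}\label{par}
2\langle az,z\rangle-\sum\nolimits_k|\sigma^kz|^2\ge\lambda|z|^2\qquad\forall\,z\in\R^{N\times n}.
\end{equation}
This is the condition used to construct weak solutions by monotonicity, see \cite{KR}.

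Without noise, one knows what regularity to expect of such solutions. They can be singular even if the coefficients are smooth \cite{SJ,SY,Mo}, but the singularities lie in a closed set of small dimension. This partial regularity theory is due, for parabolic systems, to Giaquinta and Giusti \cite{GG}, Giaquinta and Struwe \cite{GS}, Campanato \cite{Ca}, and Duzaar and Mingione \cite{DM}. It is the nonlinear counterpart of Schauder theory. Noise that depends on $Du$ has the same scaling as the diffusion, so it cannot be treated as a perturbation of that theory.

For linear scalar SPDEs, Du and Liu \cite{DL} answered a question of Krylov \cite{Kr} by proving sharp Schauder estimates in $L^\ga(\Omega)$-valued H\"older spaces. For data of H\"older exponent $\al$, Kolmogorov's theorem then gives continuous paths for the highest derivatives if $\al\ga>n+2$. For systems, however, \eqref{par} controls only moments of order close to two \cite{BV,KL}. Du, Liu and Zhang \cite{DLZ} therefore imposed a stronger condition, which we use in the following form. For $\xi\in\R^n$ define $N\times N$ matrices by
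\[
\langle a(\xi)y,y'\rangle=\langle a(y\otimes\xi),y'\otimes\xi\rangle,\qquad\sigma^k(\xi)y=\sigma^k(y\otimes\xi),
\]
and let $\check\sigma^k(\xi)$ be the skew-symmetric part of $\sigma^k(\xi)$. The condition of order $\ga\ge2$ is
\begin{equation}\label{parg}
2\langle a(\xi)y,y\rangle-\sum_k|\sigma^k(\xi)y|^2-(\ga-2)\sum_k|\check\sigma^k(\xi)y|^2\ge\lambda|\xi|^2|y|^2
\end{equation}
for all $\xi\in\R^n$ and $y\in\R^N$. It follows from \eqref{par} if $\ga=2$. It does so for every $\ga$ if the matrices $\sigma^k(\xi)$ are symmetric.

Our aim is a partial regularity theory for \eqref{main} that includes the case $\ga=2$, in every dimension.

\begin{definition}
A \emph{weak solution} of \eqref{main} is an adapted process with paths in $C([0,T];L^2_{\rm loc}(\Dom))\cap L^2(0,T;H^1_{\rm loc}(\Dom))$ that satisfies \eqref{main} when tested against functions in $C_0^\infty(\Dom)$.

A point of $\Q$ is \emph{regular} for a path of $u$ if $u$ and $Du$ are H\"older continuous in $(x,t)$ in a neighbourhood of it. The other points form the \emph{singular set} $\Sigma=\Sigma(\omega)$, which is relatively closed.
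\end{definition}

We write $\dim$ for Hausdorff dimension in the metric $|x-x'|+|t-t'|^{1/2}$, so that $\dim\Q=n+2$. The hypotheses on the coefficients are listed as Assumption (H) in \S\ref{s22}. They say that the coefficients grow linearly, and that $A$ and $H$ are $C^1$ in $z$, Lipschitz in $u$ and $\al$-H\"older in $x$, where $\al\in(0,1]$. A constant $K_1$ there measures how the Lipschitz constant in $u$ grows with $z$. It can be taken to be zero if $A$ and $H$ do not depend on $u$.

\begin{theorem}\label{thm1}
Assume {\rm(H)}, \eqref{par} and \eqref{parg}, with
\[
\al\ga\ge2 .
\]
There is $\delta_0=\delta_0(n,N,\lambda,K,\al,\ga)>0$ such that every weak solution of \eqref{main} has the following properties almost surely.
\begin{enumerate}
\item[(i)] $\dim\Sigma\le n+2-\delta_0$. In particular, $\Sigma$ has measure zero.
\item[(ii)] If $K_1=0$, then $\dim\Sigma\le n+2-2\al-\delta_0$.
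\item[(iii)] If $A$ and $H$ are affine in $z$, then $\dim\Sigma\le n-\delta_0$.
\item[(iv)] If the conditions in {\rm(ii)} and {\rm(iii)} both hold, then $\Sigma$ is empty.
\item[(v)] Suppose that $A,b,H$ are smooth in $(x,u,z)$, with derivatives locally bounded uniformly in $(t,\omega)$. Then all spatial derivatives of $u$ are continuous in $\Q\setminus\Sigma$.
\end{enumerate}
\end{theorem}

The bounds in (ii) and (iii) have the same form as the deterministic bounds of \cite{Ca,DM} and \cite{GS}, respectively. Taking $\al=1$ and $\ga=2$, we obtain a result that needs no parabolicity beyond \eqref{par}.

\begin{corollary}
Consider either of the systems
\begin{align*}
\md u&=\dv A(Du)\vd t+H^k(Du)\vd w^k_t,\\
\md u&=\dv(a(u)Du)\vd t+\sigma^k(u)Du\vd w^k_t .
\end{align*}
Suppose that $a$ and $\sigma$ are smooth, bounded and Lipschitz, and satisfy \eqref{par}. Then almost every path of a weak solution is $C^\infty$ in $x$ outside a closed set of parabolic dimension less than $n$.
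\end{corollary}

The restriction $\al\ga\ge2$ has no deterministic analogue, and it cannot be relaxed.

\begin{theorem}\label{thm2}
Let $n\ge1$, $\ga\ge2$ and $0<\al<2/\ga$. There is a linear system with $N=2$, constant coefficients and a nonrandom $C^\al$ free term that satisfies {\rm(H)}, \eqref{par} and \eqref{parg}, and has a weak solution whose gradient is almost surely unbounded in every nonempty open subset of $\Q$. Thus $\Sigma=\Q$.
\end{theorem}

Pathwise regularity for nonlinear SPDEs has mostly been studied for scalar equations. Debussche, de Moor and Hofmanov\'a \cite{DMH} treated noise of order zero. Dareiotis and Gerencs\'er \cite{DG} proved almost sure continuity at each fixed point for gradient noise. Agresti, Sauerbrey and Veraar \cite{ASV} obtained H\"older continuity for smooth transport noise, which they remove by a stochastic flow. A recent extension of the linear theory to the Dirichlet problem is \cite{Du}.

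For systems, known results include local well-posedness \cite{AV}, second derivative estimates \cite{Br}, higher integrability \cite{Ag,BeV}, and H\"older continuity under restrictions on the spread of the eigenvalues of the diffusion \cite{BF}. Flandoli and Romito \cite{FR} proved partial regularity for the Navier--Stokes equations with additive noise. We know of no earlier partial regularity theorem for \eqref{main} with noise that is nonlinear in the gradient or couples the gradients of different components.

Parts (i)--(iv) of Theorem~\ref{thm1} follow by localization (see \S\ref{s22}) from the next estimate. We say that $u$ has \emph{bounded energy} if $\sup_t\|u(t)\|_{L^2(\Dom)}+\|Du\|_{L^2(\Q)}$ is bounded by a nonrandom constant.

\begin{theorem}\label{thm3}
Under the hypotheses of Theorem~\ref{thm1}, let $u$ have bounded energy and let $\cK\subset\Q$ be compact. Let $d$ be any of the bounds in {\rm(i)--(iii)} that applies. For small $r$, the set $\Sigma\cap\cK$ is almost surely covered by a random number $Z_r$ of parabolic cylinders of radius $r$, where
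\[
\E Z_r\le Cr^{-d}
\]
and $C$ does not depend on $r$. In case {\rm(iv)} one can take $Z_r=0$.
\end{theorem}

The classical proofs iterate an excess decay estimate around each point and at every scale. In the stochastic case each step can fail. With only $\ga$ moments, the available bounds on the probabilities of failure are too weak to be summed over the $r^{-n-2}$ cylinders of radius $r$.

We work at one fixed scale instead. The solution is approximated by a sequence of regular fields on cylinders that shrink to half the original size. Their H\"older norms may grow geometrically, but their $L^2$ distance from $u$ decays at a much faster geometric rate. Approximation by solutions of frozen linear problems is the scheme of \cite{Wa,DL}, and the nested cylinders come from De Giorgi's iteration. The linear estimate that we need keeps the spatial norm inside the expectation, so that the spatial exponent can be arbitrarily large while the moment stays fixed. Brze\'zniak and Veraar \cite{BV} observed, for a model equation on the torus, that these two exponents play different roles.

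Section~\ref{s2} fixes the notation and deduces Theorem~\ref{thm1}(i)--(iv) from Theorem~\ref{thm3}. Section~\ref{s3} contains the linear estimates, and Section~\ref{s4} the regularity criterion. Theorems~\ref{thm3} and~\ref{thm2} are proved in Sections~\ref{s5} and~\ref{s6}. Theorem~\ref{thm1}(v) is proved in the Appendix.

\section{Preliminaries}\label{s2}

\subsection{Notation}
A bold letter denotes a function together with its gradient: $\bv=(v,Dv)$. We usually omit the arguments $t$ and $\omega$. Put
\[
\Pi=\R^n\times[0,1],\qquad Q_r=B_r\times[1-r^2,1],\qquad Q[\tau]=Q\cap\{t\le\tau\}.
\]
Norms over an empty set are zero. For $Q=B\times I$ let
\[
\|v\|_{\cV(Q)}=\sup_{t\in I}\|v(t)\|_{L^2(B)}+\|Dv\|_{L^2(Q)},\qquad|v|_{\kappa;Q}=\sup_{t\in I}|v(t)|_{\kappa;B}.
\]
Here $|\cdot|_{\kappa;B}$ is the $C^\kappa(B)$ norm, normalized so that $|v|_{1;B}=\sup_B|\bv|\le|v|_{\kappa;B}$ for $\kappa\ge1$. We write $\Lp X=L^p(\Omega;X)$ and $\delta_hg=g(\cdot+h)-g$.

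For a ball $B$ of radius between $1/2$ and $1$, and $1\le\kappa<\kappa'<2$, there is $m$ such that
\begin{equation}\label{interp}
|g|_{\kappa;B}\le\theta|g|_{\kappa';B}+C\theta^{-m}\|g\|_{L^2(B)},\qquad0<\theta\le1 .
\end{equation}
We also use the embedding $\cV\subset L^p$ for $2\le p\le2+4/n$.

Let $\Delta_j$, $j\ge0$, be Littlewood--Paley blocks in $x$. The symbol of $\Delta_j$ is supported in $\{2^{j-1}\le|\xi|\le2^{j+1}\}$ if $j\ge1$. The Besov space $\cB^s=B^s_{q,\ga}(\R^n)$ has the norm
\[
\|g\|_{\cB^s}=\Big(\sum\nolimits_j2^{js\ga}\|\Delta_jg\|_{L^q}^\ga\Big)^{1/\ga}.
\]
For $0<s<1$, and for functions with values in any Hilbert space, an equivalent norm is
\begin{equation}\label{diff}
\|g\|_{L^q}+\Big(\int_{|h|<1}\|\delta_hg\|_{L^q}^\ga\,|h|^{-n-s\ga}\vd h\Big)^{1/\ga}.
\end{equation}

\subsection{The singular set}\label{s22}
Write $\Phi=(A,H)$. Our standing hypothesis is the following.

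\medskip
({\bf H}) The functions $A,b,H$ take values in $\R^{N\times n}$, $\R^N$, $\ell^2(\R^N)$. They are jointly measurable, predictable in $(t,\omega)$, and
\[
|A|+|b|+|H|\le K(1+|u|+|z|).
\]
The derivative $D_z\Phi$ exists and has operator norm at most $K$. It is uniformly continuous in $(x,u,z)$, with a modulus $\varpi$ independent of $(t,\omega)$. For some $K_1\in[0,K]$,
\begin{equation}\label{hol}
\begin{split}
|\Phi(x,u,z)-\Phi(x',u',z)|\le{}&K(1+|u|+|z|)|x-x'|^\al+K|u-u'|\\
&+K_1|z|\min\{1,|u-u'|\}.
\end{split}
\end{equation}
\medskip

Condition \eqref{parg} remains true for a slightly larger $\ga$ if $\lambda$ is halved. In proving Theorems~\ref{thm1} and~\ref{thm3} we may therefore assume $\al\ga>2$. We fix $s$ and $q\in[2,\infty)$ such that
\begin{equation}\label{exps}
\frac2\ga<s<\al,\qquad2\beta:=s-\frac2\ga-\frac nq>0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm1}{\rm(i)--(iv)}]
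Take $\Dom'\Subset\Dom$ and $l>0$. Let $\tau$ be the first time at which
\[
\|u(t)\|^2_{L^2(\Dom')}+\int_0^t\|Du\|^2_{L^2(\Dom')}\vd t'\ge l,
\]
with $\tau=\infty$ if there is none. For $t>\tau$, replace the coefficients by $A=Kz$, $b=0$, $H=0$, and replace $u(t)$ by $\me^{K(t-\tau)\Delta}(1_{\Dom'}u(\tau))$. On $\{\tau=0\}$ replace $u$ by zero.

All hypotheses are preserved, since they involve no regularity in time and \eqref{par} forces $2K\ge\lambda$. The new solution has bounded energy in $\Dom'$. It equals $u$ on $\{\tau=\infty\}$, an event whose probability tends to one as $l\to\infty$. So we may assume that $u$ has bounded energy.

By Theorem~\ref{thm3}, the sum $\sum_j2^{-jd'}Z_{2^{-j}}$ over large $j$ has finite expectation for each $d'>d$. Hence $\dim(\Sigma\cap\cK)\le d$ almost surely, and $\Sigma\cap\cK$ is empty in case (iv). It remains to exhaust $\Q$ by compact sets.
\end{proof}

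\section{Auxiliary estimates for linear systems}\label{s3}

Consider
\begin{equation}\label{lin}
\md v=[\dv(aDv+F)+f]\vd t+(\sigma^kDv+G^k)\vd w^k_t,
\end{equation}
and write $R=(F,G,f)$. We call $(a,\sigma)$ \emph{admissible} if it is a predictable field, bounded by $K$ and satisfying \eqref{par}. By convexity, averages of admissible pairs are admissible.

For predictable $R$ with paths in $L^2(\Pi)$, system \eqref{lin} with $v(0)=0$ has a unique solution with paths in $\cV(\Pi)$, and this solution is continuous in $L^2(\R^n)$, see \cite{KR}. We denote it by $\cS R$.

The first lemma is a stochastic form of Meyers' estimate \cite{Ms}. Estimates of this kind are known \cite{Ag,BeV}; we prove the version that we need.

\begin{lemma}\label{meyers}
There is $p_1=p_1(n,N,\lambda,K)\in(2,3]$ such that the following holds for admissible $(a,\sigma)$ and $p\in[2,p_1]$.

{\rm(a)} The solution $v=\cS R$ satisfies
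\begin{align}
\|v\|_{\Lp\cV(\Pi)}&\le C\|R\|_{\Lp L^2(\Pi)},\label{en}\\
\|\bv\|_{\Lp L^p(\Pi)}&\le C\|(F,G)\|_{\Lp L^p(\Pi)}+C\|R\|_{\Lp L^2(\Pi)}.\label{mey}
\end{align}

{\rm(b)} Let $1/2\le r<\rho\le1$ and let $\tau$ be a stopping time. Suppose that $v$ solves \eqref{lin} in $Q_\rho[\tau]$, where $|F|,|G|\le L|v|+\phi$ and $|f|\le L|\bv|+\phi$. Then, with $C$ depending also on $L$,
\begin{equation}\label{loc}
\begin{split}
&\|v\|_{\Lp\cV(Q_r[\tau])}+\|\bv\|_{\Lp L^p(Q_r[\tau])}\\
&\qquad\le C\|\phi\|_{\Lp L^p(Q_\rho[\tau])}+C(\rho-r)^{-3}\big\||v|+\phi\big\|_{\Lp L^2(Q_\rho[\tau])}.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
We require $p_1\le2+4/n$ and $(p_1-2)K^2\le\lambda/2$. Let $\|\cdot\|$ be the norm of $L^2(\R^n)$. It\^o's formula and \eqref{par} give
\begin{equation}\label{ito}
\md\|v\|^p+c\|v\|^{p-2}\|Dv\|^2\vd t\le C\|v\|^{p-2}(\|v\|^2+\|R\|^2)\vd t+\md m_t,
\end{equation}
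where $m$ is a local martingale with $\md\langle m\rangle\le C\|v\|^{2p-2}(\|Dv\|^2+\|R\|^2)\vd t$. After localization, Gronwall's lemma yields
\[
\E\int_0^1\|v\|^{p-2}\|\bv\|^2\vd t\le C\,\E\int_0^1\|v\|^{p-2}\|R\|^2\vd t .
\]
The Burkholder--Davis--Gundy (BDG) inequality gives the same bound for $\E\sup_t\|v\|^p$. By Young's inequality this expectation is at most $C\E\|R\|_{L^2(\Pi)}^p$. Now integrate \eqref{ito} with exponent $2$, raise it to the power $p/2$ and use BDG again. This bounds $Dv$ and proves \eqref{en}.

For \eqref{mey} put $\Lambda=2K^2/\lambda$. Let $\mathcal T(F,G)=Dy$, where
\[
\md y=\Lambda\dv(Dy+F)\vd t+\Lambda^{1/2}G^k\vd w^k_t,\qquad y(0)=0 .
\]
The energy identity shows that $\mathcal T$ has norm at most one on predictable fields in $L^2(\Omega\times\Pi)$. It is bounded on predictable fields in $L^4(\Omega\times\Pi)$, by Krylov's $L^p$ estimate for the stochastic heat equation \cite[\S4]{Kr}. By interpolation, its norm on $L^p$ is at most $1+o(1)$ as $p\downarrow2$. On the other hand, the map $\Xi z=(\Lambda^{-1}az-z,\Lambda^{-1/2}\sigma z)$ satisfies
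\[
|\Xi z|^2\le\Big(1-\frac\lambda\Lambda+\frac{K^2}{\Lambda^2}\Big)|z|^2=\Big(1-\frac{\lambda^2}{4K^2}\Big)|z|^2 .
\]
So $\mathcal T\Xi$ is a strict contraction on $L^p$ for $2\le p\le p_1$, if $p_1$ is close to $2$. We have
\[
Dv=\mathcal T\Xi Dv+\mathcal T(\Lambda^{-1}F,\Lambda^{-1/2}G)+Dv^f,
\]
where $\partial_tv^f=\Lambda\Delta v^f+f$ and $v^f(0)=0$. Moreover $\|Dv^f\|_{L^p}\le C\|Dv^f\|_{\cV}\le C\|f\|_{L^2}$. The Neumann series converges in both $L^2$ and $L^p$, which gives the bound for $Dv$. The bound for $v$ follows from \eqref{en}.

For (b), put $\ell=\rho-r$. Take a cut-off $\zeta$ that equals one on $Q_{r+\ell/2}$ and vanishes near the parabolic boundary of $Q_\rho$. Up to time $\tau$, the product $\zeta v$ solves \eqref{lin} with data
\begin{gather*}
F'=\zeta F-a(v\otimes D\zeta),\qquad G'=\zeta G-\sigma(v\otimes D\zeta),\\
f'=\zeta f+\zeta_tv-(aDv+F)D\zeta .
\end{gather*}
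For every $\theta>0$,
\[
\|F'\|^2+\|G'\|^2+|\langle f',\zeta v\rangle|\le\theta\|D(\zeta v)\|^2+C_\theta\ell^{-2}\big\||v|+\phi\big\|^2_{L^2(B_\rho)}.
\]
Thus the proof of \eqref{en}, stopped at $\tau$, gives
\[
\|v\|_{\Lp\cV(Q_{r+\ell/2}[\tau])}\le C\ell^{-1}\big\||v|+\phi\big\|_{\Lp L^2(Q_\rho[\tau])}.
\]
This also bounds $v$ in $L^p$ on that cylinder. Now take $\zeta$ between $Q_r$ and $Q_{r+\ell/2}$, and apply \eqref{mey} to the data $(F',G',f')1_{\{t\le\tau\}}$. The result is \eqref{loc}.
\end{proof}

From now on we fix $p$ with $2<p<\min\{p_1,\ga\}$. A \emph{model pair} is an admissible pair $(a,\sigma)$ that is independent of $x$ and satisfies \eqref{parg}.

For a model pair, spatial derivatives of a solution $h$ of \eqref{lin} with $R=0$ solve the same system, as one sees by mollification. Repeated use of \eqref{loc} and Sobolev's embedding give, with $m=m(n)$,
\begin{equation}\label{cal}
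\big\||h|_{2;Q_r[\tau]}\big\|_{\Lp}\le C(\rho-r)^{-m}\|h\|_{\Lp L^2(Q_\rho[\tau])}.
\end{equation}
Higher derivatives are bounded in the same way, so $h$ is continuous in time with values in $C^2(B_r)$.

The next estimate loses $2/\ga+n/q$ derivatives in the supremum over time. Here $q$ can be arbitrarily large, whatever the value of $\ga$.

\begin{proposition}\label{besov}
For a model pair, $v=\cS R$ satisfies
\begin{equation}\label{bes}
\|v\|_{\Lp L^\ga_t\cB^{1+s}}+\big\||v|_{1+2\beta;\Pi}\big\|_{\Lp}\le C\|(F,G)\|_{\Lp L^\ga_t\cB^s}+C\|f\|_{\Lp L^\ga_tL^q}.
\end{equation}
If the right-hand side is finite, then $v$ is continuous in time with values in $C^{1+2\beta}(\R^n)$.
\end{proposition}

We first treat a single frequency band.

\begin{lemma}\label{band}
Let $(a,\sigma)$ be a model pair on $[0,\infty)$. Let $v$ solve \eqref{lin} with $v(0)=0$ and $F=0$. Suppose that the Fourier transforms of $f$ and $G$ are supported in $\{1/2\le|\xi|\le2\}$. Then
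\[
\sum_{l\ge0}\E\sup_{l\le t\le l+1}\|v(t)\|_{L^q}^\ga\le C\,\E\int_0^\infty\|(f,G)\|_{L^q}^\ga\vd t .
\]
\end{lemma}

\begin{proof}
The solution has frequencies in the same annulus, so $\|Dv\|_{L^q}+\|D^2v\|_{L^q}\le C\|v\|_{L^q}$. We use the BDG inequality in $L^q$, $q\ge2$ (see \cite{NVW}):
\[
\E\sup_t\Big\|\int_0^tg^k\vd w^k\Big\|_{L^q}^\ga\le C\,\E\Big(\int\|g\|^2_{L^q(\ell^2)}\vd t\Big)^{\ga/2}.
\]
Together with Gronwall's lemma, it gives
\begin{equation}\label{unit}
\E\sup_{l\le t\le l+1}\|v(t)\|_{L^q}^\ga\le C\,\E\|v(l)\|_{L^q}^\ga+C\,\E\int_l^{l+1}\|(f,G)\|_{L^q}^\ga\vd t .
\end{equation}

Suppose that the data vanish after time $t_0$. Then $\hat v(\xi,t)=\Psi_t(\xi)\hat v(\xi,t_0)$ for $t\ge t_0$, where
\[
\md\Psi=-a(\xi)\Psi\vd t+\mi\sigma^k(\xi)\Psi\vd w^k_t,\qquad\Psi_{t_0}=I .
\]
Let $1/4\le|\xi|\le4$ and let $y$ be a column of $\Psi$. The symmetric part of $\sigma^k(\xi)$ does not contribute to $\operatorname{Re}\langle y,\mi\sigma^k(\xi)y\rangle$. Hence the drift of $|y|^\ga$ is at most
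\[
\frac\ga2|y|^{\ga-2}\Big(-2\operatorname{Re}\langle a(\xi)y,y\rangle+\sum_k|\sigma^k(\xi)y|^2+(\ga-2)\sum_k|\check\sigma^k(\xi)y|^2\Big).
\]
By \eqref{parg}, applied to the real and imaginary parts of $y$, this is at most $-c|y|^\ga$.

A derivative $\partial_\xi^\nu y$ solves the same equation, with free terms bounded by the derivatives of lower order. By Young's inequality, the drift of $|\partial^\nu_\xi y|^\ga$ is at most
\[
-c|\partial_\xi^\nu y|^\ga+C\sum\nolimits_{|\nu'|<|\nu|}|\partial_\xi^{\nu'}y|^\ga .
\]
Induction gives $\E(|\partial_\xi^\nu\Psi_t|^\ga\mid\mathcal F_{t_0})\le C\me^{-c(t-t_0)}$ for $|\nu|\le n$.

Take $\chi\in C_0^\infty(\{1/4<|\xi|<4\})$ equal to one on the annulus. Then $v(t)$ is the convolution of $v(t_0)$ with a random kernel whose $L^1$ norm is at most $C\|\chi\Psi_t\|_{H^n}$. Conditioning on $\mathcal F_{t_0}$, we obtain
\begin{equation}\label{decay}
\E\|v(t)\|_{L^q}^\ga\le C\me^{-c(t-t_0)}\,\E\|v(t_0)\|_{L^q}^\ga .
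\end{equation}

In general, split the data over the intervals $(i,i+1]$. By \eqref{unit}, \eqref{decay} and Minkowski's inequality,
\[
\Big(\E\sup_{l\le t\le l+1}\|v\|_{L^q}^\ga\Big)^{1/\ga}\le C\sum_{i\le l}\me^{-c(l-i)}\Big(\E\int_i^{i+1}\|(f,G)\|_{L^q}^\ga\vd t\Big)^{1/\ga}.
\]
Young's inequality for sequences completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{besov}]
For $t>1$ put $a=KI$, $\sigma=0$ and $R=0$. For $j\ge1$, apply Lemma~\ref{band} to $(\Delta_jv)(2^{-j}x,4^{-j}t)$, including $\dv F$ in the drift. In the original variables,
\begin{multline*}
\E\int_0^1\|\Delta_jv\|_{L^q}^\ga\vd t+4^{-j}\,\E\sup_{t\le1}\|\Delta_jv\|_{L^q}^\ga\\
\le C\,\E\int_0^1\big(2^{-j\ga}\|\Delta_j(F,G)\|_{L^q}^\ga+4^{-j\ga}\|f\|_{L^q}^\ga\big)\vd t .
\end{multline*}
For $j=0$ this follows from the proof of \eqref{unit}. Multiply by $2^{j(1+s)\ga}$ and sum over $j$. Since $s<1$ and $\cB^{1+s-2/\ga}\subset C^{1+2\beta}$, we get \eqref{bes} with $L^\ga_\omega$ in place of $\Lp$. Each block is continuous in time and the series converges uniformly, which gives the continuity.

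The same estimate applies to $R1_{\{t\le\tau\}}$ for any stopping time $\tau$. To pass from $\ga$ to $p$, we use Lenglart's inequality \cite[Ch.~IV, \S4]{RY} with $\kappa=p/\ga$. It states that if $X,Y$ are continuous, adapted, nondecreasing and start from zero, and $\E X_\tau\le\E Y_\tau$ for all stopping times $\tau\le1$, then $\E X_1^\kappa\le C_\kappa\E Y_1^\kappa$ for $0<\kappa<1$.
\end{proof}

\section{Interior H\"older estimates for small solutions}\label{s4}

Let $(a,\sigma)$ be a model pair. Let $u$, with paths in $\cV(Q_1)$, be a weak solution of
\begin{equation}\label{pert}
\md u=[\dv(aDu+F(x,\bu))+f(x,\bu)]\vd t+[\sigma^kDu+G^k(x,\bu)]\vd w^k_t
\end{equation}
in $Q_1$, where $R=(F,G,f)$ is predictable in $(t,\omega)$. Let $\mu_t\ge0$ be a continuous nondecreasing adapted process. Let $L\ge1$ and $\eps,\delta\in(0,1]$. We assume the following whenever $\mu_t<\delta$. Here $U,V$ range over $\R^N\times\R^{N\times n}$.
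\begin{enumerate}
\item[(R1)] $F$ and $G$ are $C^1$ in $z$, and $(a+D_zF,\sigma+D_zG)$ is admissible. If $|V|\le\delta$, then $|R(x,U)-R(x,V)|\le L|U-V|$ for all $U$.
\item[(R2)] If $|U|,|V|\le2\delta$, then $|R(x,U)-R(x,V)|\le\eps|U-V|$.
\item[(R3)] $|R(x,0)|\le\mu_t$. If $|V|\le\delta$, then
\[
|(F,G)(x,V)-(F,G)(x',V)|\le(\mu_t+L|V|)|x-x'|^\al .
\]
\end{enumerate}

\begin{theorem}\label{eps}
There is $\eps>0$, depending only on $n,N,\lambda,K,L$ and the fixed exponents, with the following property. If {\rm(R1)--(R3)} hold with this $\eps$ and some $\delta$, then
\[
\Prob\big(|u|_{1+\beta;Q_{1/2}}>\delta\big)\le C\cE^p,\qquad\cE:=\|\bu\|_{\Lp L^p(Q_1)}+\|\mu_1\wedge1\|_{\Lp}.
\]
The constant $C$ depends on the same quantities and on $\delta$.
\end{theorem}

\begin{proof}
We may assume $\cE<\infty$. In Steps 1--3 the constants do not depend on $\eps$, $\delta$ or $j$.

\smallskip
\emph{Step 1. The approximating sequence.} Let $Q^i=Q_{(1+2^{-i})/2}$. Choose smooth functions $0\le\zeta_j\le1$ on $\Pi$ with $\zeta_j=1$ on $Q^{3j+1}$, $\zeta_j=0$ off $Q^{3j}$, and $|D\zeta_j|\le C8^j$. Put $\Gamma=2^9$ and define $\eta_j>0$ by
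\begin{equation}\label{eta}
L(\eta_j/\delta)^{p/2-1}=\eps\Gamma^{-j}.
\end{equation}

We construct decompositions $u=v_j+e_j$ and decreasing stopping times $\tau_j$ with values in $[0,1]\cup\{\infty\}$. Start with $v_0=y_0=h_0=0$ and $e_0=u$. Let $\tau_0$ be the first time at which $\mu_t\ge\delta$ or $\|\bu\|_{L^p(Q^0[t])}\ge\eta_0$.

Given $v_j$ and $\tau_j$, put $\chi_j=\zeta_j1_{\{t\le\tau_j\}}$ and
\begin{gather*}
e_{j+1}=\cS\big(\chi_j[R(\bu)-R(\bv_j)]\big),\qquad y_{j+1}=\cS\big(\chi_jR(\bv_j)\big),\\
h_{j+1}=u-\cS\big(\chi_jR(\bu)\big),\qquad v_{j+1}=u-e_{j+1}=y_{j+1}+h_{j+1}.
\end{gather*}
Then $h_{j+1}$ solves the homogeneous model system in $Q^{3j+1}[\tau_j]$. Let $\tau_{j+1}$ be the minimum of $\tau_j$ and the first time $t$ at which
\begin{equation}\label{stop}
|v_{j+1}|_{1;Q^{3j+2}[t]}\ge\delta\qquad\text{or}\qquad\|\be_{j+1}\|_{L^p(Q^{3j+3}[t])}\ge\eta_{j+1}.
\end{equation}

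The estimates below show inductively that both quantities are finite and right-continuous up to $\tau_j$, and that the second is continuous. By construction,
\begin{equation}\label{small}
|\bv_j|\le\delta\ \text{ a.e. in }Q^{3j-1}[\tau_j],\qquad\|\be_j\|_{L^p(Q^{3j}[\tau_j])}\le\eta_j,
\end{equation}
where $Q^{-1}$ is read as $Q^0$.

\smallskip
\emph{Step 2. The errors decay fast.} Put $I_0=\|\bu\|_{\Lp L^2(Q_1)}$, and
\[
I_j=\|e_j\|_{\Lp\cV(\Pi)}\quad(j\ge1),\qquad J_j=\|\be_j\|_{\Lp L^p(Q^{3j}[\tau_j])}\quad(j\ge0).
\]
In $Q^{3j}[\tau_j]$, use (R2) where $|\be_j|\le\delta$ and (R1) elsewhere. This gives
\[
|R(\bu)-R(\bv_j)|\le\eps|\be_j|+L\delta^{1-p/2}|\be_j|^{p/2}.
\]
Hence \eqref{en}, \eqref{eta} and \eqref{small} imply
\begin{equation}\label{Irec}
I_{j+1}\le C\eps(I_j+\Gamma^{-j}J_j).
\end{equation}
From (R1) and \eqref{mey} we also get
\begin{equation}\label{crude}
\|\be_{j+1}\|_{\Lp L^p(\Pi)}\le CJ_j .
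\end{equation}

To gain a small factor in $L^p$, we use the parabolicity of the full system. In $Q^{3j+2}[\tau_{j+1}]$ we have $\chi_j=1$, and the data of $e_{j+1}$ are
\[
[R(u,Du)-R(u,Dv_{j+1})]+[R(u,Dv_{j+1})-R(\bv_{j+1})]+[R(\bv_{j+1})-R(\bv_j)].
\]
The $(F,G)$ components of the first bracket combine with $(aDe_{j+1},\sigma De_{j+1})$ to give $(\tilde aDe_{j+1},\tilde\sigma De_{j+1})$. The pair $(\tilde a,\tilde\sigma)$ is an average of the pairs in (R1), so it is admissible. By \eqref{small}, the second bracket is bounded by $L|e_{j+1}|$ and the third by
\[
\phi=\eps|\be_{j+1}-\be_j|.
\]
The whole $f$ component is bounded by $L|\be_{j+1}|+\phi$. So \eqref{loc} applies between $Q^{3j+3}$ and $Q^{3j+2}$, whose radii differ by $2^{-3j-4}$. Using \eqref{crude} for the $L^p$ norm of $\phi$, we find
\[
J_{j+1}\le C\eps J_j+C\Gamma^j(I_{j+1}+\eps I_j).
\]
Together with \eqref{Irec}, this yields
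\begin{equation}\label{fast}
I_j+\Gamma^{-j}J_j\le C(C_0\eps)^j\cE .
\end{equation}
From now on we assume $C_0\eps\le1/2$.

\smallskip
\emph{Step 3. The H\"older norms grow at a fixed rate.} Let $M_0=0$. For $j\ge1$ let $M_j$ be the $\Lp$ norm of
\[
\|y_j\|_{L^\ga_t\cB^{1+s}}+|y_j|_{1+2\beta;\Pi}.
\]
Before $\tau_0$ we have $|R(\bu)|\le\mu_1\wedge1+L|\bu|$. Since $y_j+e_j=\cS(\chi_{j-1}R(\bu))$, estimates \eqref{en}, \eqref{fast} and \eqref{cal} give, for $j\ge1$,
\begin{equation}\label{hy}
\|y_j\|_{\Lp\cV(\Pi)}\le C\cE,\qquad\big\||h_j|_{2;Q^{3j-1}[\tau_{j-1}]}\big\|_{\Lp}\le C^j\cE .
\end{equation}

Fix a time $t<\tau_j$ in the time interval of $Q^{3j}$, and let $B$ be the base of that cylinder. Put $g=\zeta_j(F,G)(\cdot,\bv_j)$. By (R2) and (R3), $|R(\bv_j)|\le\mu_t+|\bv_j|$ in $B$. Moreover, for $|h|<1$,
\[
|\delta_hg|\le|\delta_h\mathbf y_j|+C8^j\big(\mu_t+|y_j|_{1;B}+|h_j|_{2;B}\big)|h|^\al\,1_{B_2}.
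\]
Indeed, if both points lie in $B$, this follows from (R2), (R3) and $v_j=y_j+h_j$. Otherwise $\zeta_j$ vanishes at one of them, and we use the bound on $D\zeta_j$. Since $s<\al$, \eqref{diff} gives
\[
\|g\|_{\cB^s}+\|\zeta_jf(\cdot,\bv_j)\|_{L^q}\le C\|y_j\|_{\cB^{1+s}}+C8^j\big(\mu_t+|y_j|_{1;B}+|h_j|_{2;B}\big).
\]
By \eqref{interp}, $8^j|y_j|_{1;B}\le|y_j|_{1+2\beta;B}+C^{j+1}\|y_j\|_{L^2}$. Proposition~\ref{besov} and \eqref{hy} now imply
\[
M_{j+1}\le CM_j+C^{j+1}\cE .
\]
Consequently there is $C_1\ge1$ such that
\begin{equation}\label{slow}
\big\||v_j|_{1+2\beta;Q^{3j-1}[\tau_{j-1}]}\big\|_{\Lp}\le C_1^j\cE,\qquad j\ge1 .
\end{equation}

\smallskip
\emph{Step 4. Conclusion.} Put
\[
\Theta=\sum_{j\ge1}|v_j-v_{j-1}|_{1+\beta;Q^{3j-1}[\tau_{j-1}]}.
\]
The first term is bounded by \eqref{slow}. For $j\ge2$ we have $v_j-v_{j-1}=e_{j-1}-e_j$, and we apply \eqref{interp} with $\theta=(2C_1)^{-j}$. By \eqref{fast} and \eqref{slow},
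\[
\|\Theta\|_{\Lp}\le C\cE+C\cE\sum_{j\ge2}\big(2^{-j}+(2C_1)^{mj}(C_0\eps)^{j-1}\big).
\]
We now choose $\eps$ so that
\[
C_0\eps\max\big\{(2C_1)^m,\ \Gamma^{1+2/(p-2)}\big\}\le\tfrac12 .
\]
Then $\|\Theta\|_{\Lp}\le C\cE$. Also $J_j/\eta_j\le C_\delta2^{-j}\cE$, by \eqref{eta} and \eqref{fast}. By Chebyshev's inequality, outside an event of probability at most $C_\delta\cE^p$ we have
\[
\mu_1<\delta,\qquad\Theta<\delta,\qquad\|\be_j\|_{L^p(Q^{3j}[\tau_j])}<\eta_j\quad\text{for all }j\ge0 .
\]
These inequalities give $\tau_0=\infty$. Since $|v_j|_{1;Q^{3j-1}[\tau_{j-1}]}\le\Theta$, they also exclude both alternatives in \eqref{stop}. Hence $\tau_j=\infty$ for all $j$, and $|v_j|_{1+\beta;Q_{1/2}}\le\Theta<\delta$. Finally, $e_j\to0$ in $\cV(\Pi)$ almost surely, by \eqref{fast}. Therefore $|u|_{1+\beta;Q_{1/2}}\le\delta$.
\end{proof}

\section{Estimates of the singular set for general systems}\label{s5}

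In this section we prove Theorem~\ref{thm3}. Along the given solution, $b=\tilde b\,(1+|u|+|Du|)$ with a predictable field $|\tilde b|\le K$. We replace $b$ by $\tilde b\,(1+|u|+|z|)$, which is Lipschitz in $(u,z)$. Put
\[
\vartheta=\al p\ \text{ if }K_1=0,\qquad\vartheta=\al(p_1-p)\ \text{ otherwise},
\]
and let $W=(Du,\Phi(x,\bu))$.

\begin{lemma}\label{frac}
Let $u$ have bounded energy and let $\cK\subset\Q$ be compact. For small $h$,
\[
\E\int_\cK|\bu|^{p_1}<\infty,\qquad\E\int_\cK|\delta_hW|^p\le C|h|^\vartheta .
\]
Almost surely, the interior of every cylinder $Q\Subset\Q$ with $|u|_{1+\beta;Q}<\infty$ consists of regular points.
\end{lemma}

\begin{proof}
Write $\Phi(x,\bu)=(\tilde aDu,\tilde\sigma Du)+\Phi(x,u,0)$, with $(\tilde a,\tilde\sigma)$ admissible. The first claim follows from \eqref{loc} with exponent $p_1$, after scaling and covering.

In the same way, $\delta_h[\Phi(x,\bu)]$ is an admissible pair applied to $D\delta_hu$, plus a remainder. By \eqref{hol} the remainder is bounded by
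\[
C(1+|\bu|)|h|^\al+K|\delta_hu|+K_1|Du|\min\{1,|\delta_hu|\}.
\]
Locally, $\|\delta_hu\|_{L^{p_1}}\le|h|\|Du\|_{L^{p_1}}$. Since $p_1-p\le p$, H\"older's inequality gives
\[
\E\int_\cK|Du|^p\min\{1,|\delta_hu|\}^p\le\E\int_\cK|Du|^p|\delta_hu|^{p_1-p}\le C|h|^{p_1-p}.
\]
With $b$ evaluated along $u$, the difference $\delta_hb$ is the divergence of $\int_0^1b(\cdot+\theta h)\vd\theta\otimes h$. This field is locally $O(|h|)$ in $\Lp L^p$. Applying \eqref{loc} to $\delta_hu$ proves the second claim.

Locally $\E\int\|H(x,\bu)\|_{L^2}^p\vd t<\infty$. By BDG, the stochastic integral in \eqref{main} is therefore locally in $W^{\kappa,p}_tL^2_x$ for every $\kappa<1/2$. As $p>2$, it is H\"older continuous in time. Hence $u$ is almost surely locally H\"older continuous in time with values in $H^{-1}_{\rm loc}$. Interpolation with the $C^{1+\beta}$ bound gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
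Consider cylinders $\cC=B_r(x_0)\times[t_0,t_0+r^2]$, with inner parts $\cC'=B_{r/2}(x_0)\times[t_0+\frac34r^2,t_0+r^2]$. Call $\cC$ \emph{bad} if $|u|_{1+\beta;\cC'}=\infty$. Choose such cylinders with bounded overlap, lying in a fixed compact subset of $\Q$, so that the interiors of their inner parts cover $\cK$. Let $Z_r$ be the number of bad ones. By Lemma~\ref{frac} they cover $\Sigma\cap\cK$.

For one cylinder put $\av{g}_\kappa=(\E\fint_\cC|g|^\kappa)^{1/\kappa}$ and
\[
\cM=\av{1+|\bu|}_{p_1},\qquad\cN^p=\E\fint_\cC\fint_{B_r(x_0)}|W(x,t)-W(x',t)|^p\vd x'\vd x\vd t .
\]
Lemma~\ref{frac} gives
\begin{equation}\label{sums}
\sum\nolimits_\cC\cM^{p_1}\le Cr^{-n-2},\qquad\sum\nolimits_\cC\cN^p\le Cr^{\vartheta-n-2}.
\end{equation}

\smallskip
\emph{Step 1. Poincar\'e inequalities.} Let $\psi_r$ be a smooth radial mollifier of radius $r$ centred at $x_0$. Put
\[
c(t)=\int u\psi_r\vd x,\qquad P(t)=-\int u\otimes D\psi_r\vd x .
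\]
Let $c_0,P_0$ be their values at $t_0$, and let $S=1+|c_0|+|P_0|$. With the coefficients evaluated along $u$,
\begin{align*}
\md c&=\int(b\psi_r-AD\psi_r)\vd x\vd t+\int H^k\psi_r\vd x\vd w^k_t,\\
\md P&=\int(AD^2\psi_r-b\otimes D\psi_r)\vd x\vd t-\int H^k\otimes D\psi_r\vd x\vd w^k_t .
\end{align*}
If $\md X=X'\vd t+X''\vd w$ and $\kappa\ge2$, then BDG gives
\begin{equation}\label{bdg}
\Big\|\sup_{t_0\le t\le t_0+r^2}|X(t)-X(t_0)|\Big\|_{L^\kappa_\omega}\le Cr^2\av{X'}_\kappa+Cr\av{X''}_\kappa .
\end{equation}
Wherever $A$ or $H$ is integrated against a derivative of $\psi_r$, we may subtract its spatial mean. Combining \eqref{bdg} with the Poincar\'e inequality in $x$, we obtain
\begin{equation}\label{poin}
\av{u-c_0}_{p_1}\le Cr\cM,\qquad\av{Du-P_0}_p\le C(\cN+r\cM).
\end{equation}
The same argument gives $\av{Du-P_0}_{p_1}\le C\cM$. Hence $\av{S}_{p_1}\le C\cM$.

Below we map $\cC$ onto $Q_1$ by parabolic scaling, with Wiener processes $r^{-1}(w^k_{t_0+r^2t}-w^k_{t_0})$. The constant $L$ will depend only on $K$. It fixes $\eps$ in Theorem~\ref{eps}, and we choose $\delta$ afterwards.

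\smallskip
\emph{Step 2. Parts {\rm(i)} and {\rm(ii)}.} Put
\[
m(t)=c_0+\int_{t_0}^tH^k(x_0,t',c_0,P_0)\vd w^k_{t'},\qquad\ell=m(t)+P_0(x-x_0).
\]
The rescaled function $\tilde u=(u-\ell)/r$ solves \eqref{pert}, with the model pair $(a,\sigma)=D_z\Phi(x_0,c_0,P_0)$ and
\begin{align*}
(F,G)(x,v,z)&=\Phi(x_0+rx,\ell+rv,P_0+z)-\Phi(x_0,c_0,P_0)-(az,\sigma z),\\
f(x,v,z)&=r\,b(x_0+rx,\ell+rv,P_0+z).
\end{align*}
Define
\[
\nu_t=r^\al S+\sup_{t_0\le t'\le t}|m(t')-c_0|,\qquad\mu_t=C_2\big(\nu_t+K_1S\min\{1,\nu_t\}\big),
\]
where $C_2=C_2(K)\ge1$ is large. Note that $|\ell-c_0|\le\nu_t$.

Suppose $\mu_t<\delta$. Then $r\le\nu_t<\delta$ and $K_1Sr<\delta$. By \eqref{hol}, for $|z|\le2$ the Lipschitz constant of $R$ in $v$ is at most $Cr(1+K_1S)\le C\delta$. The Lipschitz constant of $R$ in $z$ is at most $C$ everywhere, and at most $\varpi(C\delta)+C\delta$ on $\{|(v,z)|\le2\delta\}$. This gives (R1), and (R2) for small $\delta$. Again by \eqref{hol}, both $|R(x,0)|$ and the $\al$-H\"older constant of $(F,G)(\cdot,V)$, for $|V|\le\delta$, are at most $C(1+K_1S)\nu_t$. This gives (R3).

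It remains to estimate $\cE$. If $\av{g}_{p_1}\le Cr^\al\cM$, then H\"older's inequality yields
\begin{equation}\label{prod}
\av{\,|g|+K_1S\min\{1,|g|\}\,}_p^p\le Cr^\vartheta\cM^{p_1}.
\end{equation}
By \eqref{bdg} this applies to $g=\nu_{t_0+r^2}$, and so it bounds the contribution of $\mu$. It also applies to $g=u-c_0$. With \eqref{hol} and \eqref{poin}, this gives
\[
\av{H(x,\bu)-H(x_0,c_0,P_0)}_p^p\le C(\cN^p+r^\vartheta\cM^{p_1}).
\]
Now apply \eqref{bdg} to $c-m$, whose drift has norm at most $C(\cN/r+\cM)$. We get the same bound for $\av{(c-m)/r}_p^p$. Since $(c-m)/r$ is the weighted mean of $\tilde u$, and $D\tilde u=Du-P_0$, the Poincar\'e inequality and Theorem~\ref{eps} give
\[
\Prob(\cC\text{ is bad})\le C\cE^p\le C(\cN^p+r^\vartheta\cM^{p_1}).
\]
By \eqref{sums}, $\E Z_r\le Cr^{\vartheta-n-2}$.

\smallskip
\emph{Step 3. Part {\rm(iii)}.} Now $D_z\Phi$ does not depend on $z$, and we rescale $\tilde u=u-c_0$ without dividing by $r$. This solves \eqref{pert} with $(a,\sigma)=D_z\Phi(x_0,c_0)$ and
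\begin{align*}
(F,G)(x,v,z)&=r\Phi(x_0+rx,c_0+v,z/r)-(az,\sigma z),\\
f(x,v,z)&=r^2b(x_0+rx,c_0+v,z/r).
\end{align*}
The Lipschitz constant of $R$ in $v$ is at most $C(r+K_1|z|)$. Its Lipschitz constant in $z$ is at most $C\min\{1,\varpi(r+|v|)+r\}$. The $\al$-H\"older constant of $(F,G)$ in $x$ is at most $C(rS+|v|+|z|)$, and $|R(x,0)|\le CrS$. So (R1)--(R3) hold with $\mu=C_2rS$ and small $\delta$. By \eqref{poin}, $\cE\le Cr\cM$. Hence
\[
\Prob(\cC\text{ is bad})\le Cr^p\cM^p,\qquad\E Z_r\le Cr^{p-n-2}.
\]
Thus (i)--(iii) hold with $\delta_0=\al\min\{p-2,p_1-p\}$.

\smallskip
\emph{Step 4. Part {\rm(iv)}.} If also $K_1=0$, then \eqref{hol} shows that $D_z\Phi$ does not depend on $u$. For small $r$, the function $R$ of Step 3 is therefore globally $\eps$-Lipschitz in $(v,z)$. For any $\kappa\in(0,1)$, the function $\kappa\tilde u$ satisfies the hypotheses of Theorem~\ref{eps}, with nonlinearity $\kappa R(x,\cdot/\kappa)$, with $\kappa\mu$ in place of $\mu$, and with the same constants. Hence $\Prob(\cC\text{ is bad})\le C(\kappa r\cM)^p$. Letting $\kappa\to0$ gives $Z_r=0$ almost surely.
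\end{proof}

\section{Sharpness of the threshold}\label{s6}

The operator below is the one that produces the blow-up of moments in \cite{KL}; see also \cite{BV}. We show that it also produces singularities along almost every path.

\begin{proof}[Proof of Theorem~\ref{thm2}]
Identify $\R^2$ with $\mathbf C$. Choose $\theta>0$ and $\al'>\al$ such that
\[
\ga<\kappa:=1+\frac2{\theta^2}<\frac2{\al'}.
\]
Consider
\[
\md u=[\Delta u+D_1F]\vd t+\mi\theta D_1u\vd w_t,\qquad u(0)=0,\qquad F(x)=\sum_{j\ge1}2^{-j\al}\me^{\mi2^jx_1}.
\]
Since $\al<1$, we have $F\in C^\al$. Since $(\ga-1)\theta^2<2$, conditions \eqref{par} and \eqref{parg} hold. The one-dimensional periodic problem has a unique weak solution, which we regard as a function on $\R^n$. Its derivative is
\[
D_1u=-\sum_{j\ge1}2^{-j\al}Y_j(t)\me^{\mi2^jx_1},\qquad\md Y_j=4^j(1-Y_j)\vd t-\theta2^jY_j\vd w_t,
\]
with $Y_j(0)=0$. With $\nu=1+\theta^2/2$,
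\[
Y_j(t)=4^j\int_0^t\exp\big(-\nu4^j(t-t')-\theta2^j(w_t-w_{t'})\big)\vd t'.
\]

Define $T_j$ by $\me^{\nu T_j}=2^{j\al'}$. A given interval $I\subset(0,T)$ contains at least $c4^j/j$ disjoint blocks of length $4^{-j}(1+T_j)$, for large $j$. For each block, restrict the integral to its initial part of length $4^{-j}$. At the end of the block we then have
\[
Y_j\ge\Xi\exp\big(-\nu T_j+\theta\sqrt{T_j}\,\Xi'\big).
\]
Here $\Xi>0$ has a fixed law, $\Xi'$ is an independent standard Gaussian, and both depend only on the increments of $w$ in the block.

Let $c_1>0$ be a median of $\Xi$. Since $2\nu/\theta^2=\kappa$, the event $\{\Xi\ge c_1,\ \theta\Xi'\ge2\nu\sqrt{T_j}\}$ has probability at least
\[
cT_j^{-1/2}\me^{-\kappa\nu T_j}\ge cj^{-1/2}2^{-j\al'\kappa}.
\]
On this event $Y_j\ge c_12^{j\al'}$. Different blocks are independent and $\al'\kappa<2$. By the Borel--Cantelli lemma, almost surely, for all rational intervals $I$,
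\begin{equation}\label{blow}
\sup_{t\in I}2^{-j\al}Y_j(t)\to\infty\qquad\text{as }j\to\infty .
\end{equation}

Suppose that $D_1u$ is bounded for $x_1\in J$ and $t\in I$, where $J$ is an interval. Take a nonzero $\varphi\in C_0^\infty(J)$ with $0\le\varphi\le1$. For large $j_0$, the matrix $(\hat\varphi(2^j-2^l))_{j,l\ge j_0}$ is uniformly diagonally dominant. Hence, for square summable $(d_j)$,
\[
\sum_{j\ge j_0}|d_j|^2\le C\int_J\Big|\sum_{j\ge j_0}d_j\me^{\mi2^jx_1}\Big|^2\vd x_1 .
\]
The finitely many terms with $j<j_0$ are bounded on $I$. So $2^{-j\al}Y_j(t)$ is bounded uniformly in $j$, first for almost every $t\in I$ and then, by continuity, for every $t\in I$. This contradicts \eqref{blow}.
\end{proof}

\appendix
\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\section*{Appendix}

We prove Theorem~\ref{thm1}(v). The first step is a form of Bony's paralinearization, for which we use Meyer's telescoping argument \cite{Me}.

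\begin{lemma}\label{para}
Let $\Psi$ be a smooth function with values in a Hilbert space. Let $\theta>0$, $\kappa\in(0,1)$, and $Z\in H^\theta\cap C^\kappa(\R^n)$. For $j\ge1$,
\[
\|\Delta_j\Psi(Z)-\Psi'(Z)\Delta_jZ\|_{L^2}\le C2^{-j(\theta+\kappa)}\|Z\|_{H^\theta}.
\]
The constant depends on $\theta,\kappa,|Z|_\kappa$ and on local bounds for finitely many derivatives of $\Psi$.
\end{lemma}

\begin{proof}
We have $\Psi(Z)-\Psi(0)=\sum_im_i\Delta_iZ$, where
\[
m_i=\int_0^1\Psi'\Big(\sum\nolimits_{i'<i}\Delta_{i'}Z+t\Delta_iZ\Big)\vd t .
\]
These functions satisfy $|m_i-\Psi'(Z)|\le C2^{-i\kappa}$ and $|D^lm_i|\le C2^{i(l-\kappa)}$ for $l\ge1$.

If $i\le j-3$, only frequencies of $m_i$ of size at least $2^{j-2}$ contribute to $\Delta_j(m_i\Delta_iZ)$. Its norm is thus at most $C2^{-jl}2^{i(l-\kappa)}\|\Delta_iZ\|_{L^2}$, and we take $l>\theta+\kappa$. If $i\ge j-2$, the H\"older continuity of $\Psi'(Z)$ gives
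\[
\|\Delta_j(m_i\Delta_iZ)-\Psi'(Z)\Delta_j\Delta_iZ\|_{L^2}\le C2^{-j\kappa}\|\Delta_iZ\|_{L^2}.
\]
Summing over $i$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}{\rm(v)}]
Fix a ball $B\Subset\Dom$, times $t_0<t_1\le t_0+1$ in $(0,T)$, and numbers $M>0$ and $\kappa\in(0,1)$. We may assume that $B$ is centred at the origin. Put
\[
\tau=t_1\wedge\inf\{t\ge t_0:|u(t)|_{1+\kappa;B}>M\}.
\]
This is a stopping time, because the H\"older norm is lower semicontinuous on $L^2(B)$. We claim that for every $\theta>0$ and $\zeta\in C_0^\infty(B\times(t_0,\infty))$,
\begin{equation}\label{boot}
\E\sup_{t_0\le t\le\tau}\|\zeta u\|_{H^\theta}^2+\E\int_{t_0}^\tau\|\zeta u\|^2_{H^{1+\theta}}\vd t<\infty .
\end{equation}
This is true for $\theta=\kappa/2$. Assume it for some $\theta$.

Choose a cut-off $0\le\zeta'\le1$ of the same class that equals one near $\operatorname{supp}\zeta$. Put $Z=(\zeta'x,\zeta'u,D(\zeta'u))$. Before $\tau$, the field $Z$ is bounded in $C^\kappa$, and $Z=(x,\bu)$ near $\operatorname{supp}\zeta$. Its first two components have one more derivative than the third.

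We apply Lemma~\ref{para} to $\Phi$ and $b$, extended smoothly in $x$ outside $B$. We also use the commutator bound
\[
\|[\Delta_j,\zeta]g\|_{L^2}\le C2^{-j(1+\theta)}\sup\nolimits_i2^{i\theta}\|\Delta_ig\|_{L^2}.
\]
With $X=1+\|\zeta'u\|_{H^{1+\theta}}$, we obtain for $j\ge1$
\begin{gather*}
\|\Delta_j(\zeta\Phi(Z))-D_z\Phi(Z)D\Delta_j(\zeta u)\|_{L^2}\le C2^{-j(\theta+\kappa)}X,\\
\|\Delta_j(\zeta b(Z)-A(Z)D\zeta+\zeta_tu)\|_{L^2}\le C2^{-j\theta}X .
\end{gather*}
The function in the second line is the divergence of a field of norm at most $C2^{-j(1+\theta)}X$. Thus, up to time $\tau$, $\Delta_j(\zeta u)$ solves \eqref{lin} with the admissible pair $D_z\Phi(Z)$ and with data of $L^2$ norm at most $C2^{-j(\theta+\kappa)}X$. Estimate \eqref{en} with exponent $2$, summed over $j$, gives \eqref{boot} for $\theta+\kappa/2$. This proves the claim.

By Sobolev's embedding and the continuity of $u$ in $L^2_{\rm loc}$, all spatial derivatives of $u$ are almost surely continuous in $B\times(t_0,\tau)$. Let $B,t_0,t_1,M,\kappa$ range over rational values. Every regular point lies in one of these countably many sets, which completes the proof.
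\end{proof}

\end{document}
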